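# Ergodicity of the Gibbs dynamics for fractional wave equations with a Hartree nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a fractional wave equation with a smooth defocusing Hartree nonlinearity on the four-dimensional torus, without damping or forcing. Its Gibbs measure lives in negative Sobolev spaces and is invariant. We prove that the flow is ergodic, and in fact weakly mixing, when the order of the dispersion is slightly larger than one. The nonlinearity may be arbitrarily weak. To our knowledge, this is the first ergodicity theorem for the Gibbs measure of a deterministic nonlinear dispersive equation on a compact domain. The proof shows that the high frequencies of the solution act as a heat bath for its low frequencies.

## 1. Introduction

This article concerns the long time behaviour of the fractional wave equation

$$\partial_t^2u+(1-\Delta)^\alpha u+(V*u^2)u=0,\qquad (t,x)\in\mathbb R\times\mathbb T^4. \tag{1.1}$$

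Here $u$ is real-valued, $\mathbb T^4=(\mathbb R/2\pi\mathbb Z)^4$ carries the normalized Lebesgue measure, and $1<\alpha\le1.01$. The potential $V$ is real and even, and for some $\beta\in(0,1]$ and $c>0$ it satisfies

$$\widehat V(0)=0,\qquad 0<\widehat V(q)\lesssim e^{-c|q|^\beta}\quad\text{for }q\ne0. \tag{1.2}$$

An example is any positive multiple of a heat kernel with its mean removed.

Forcella and Pocovnicu [8] constructed invariant Gibbs dynamics for fractional wave equations on $\mathbb T^2$ with odd power nonlinearities. Their work belongs to the programme begun by Lebowitz, Rose and Speer [14] and Bourgain [3, 4]. Invariance gives recurrence, but it does not say that the measure describes the statistics of an individual solution. For instance, the linear equation preserves a Gaussian measure, and all of its solutions are almost periodic. The property that statistical mechanics needs is ergodicity, and our purpose is to prove it for (1.1).

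### 1.1. Gibbs measures

Write $e_n=e^{in\cdot x}$, $\omega_n=\langle n\rangle^\alpha$, $v=\partial_tu$ and $\vec u=(u,v)$. Let $\pi_N$ be the projection onto the frequencies $|n|\le N$. Let $\mu$ be the centered Gaussian measure under which $u$ has covariance $(1-\Delta)^{-\alpha}$ and $v$ is an independent white noise. It is supported on $\mathcal H=H^{-1}\times H^{-1-\alpha}$, and $u\notin L^2$ almost surely.

For $q\neq0$, the Fourier coefficient $\widehat{(\pi_Nu)^2}(q)$ converges in every $L^r(\mu)$, $r<\infty$, to an element $\sigma_q$ of the second Wiener chaos. Indeed,

$$\mathbb E_\mu|\sigma_q|^2=2\sum_n\omega_n^{-2}\omega_{q-n}^{-2}\lesssim\langle q\rangle^{4-4\alpha}. \tag{1.3}$$

We define $V*u^2=\sum_{q\ne0}\widehat V(q)\sigma_qe_q$. No Wick constant appears, because $\widehat V(0)=0$. The Gibbs measure is

$$d\rho=\mathcal Z^{-1}e^{-W}d\mu,\qquad W=\frac14\sum_{q\ne0}\widehat V(q)|\sigma_q|^2 .$$

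Since $0\le W<\infty$ almost surely, $\rho$ is equivalent to $\mu$ and $\rho\lesssim\mu$. The measures $\rho_N$ defined with $W(\pi_Nu)$ satisfy the same bound uniformly, and converge to $\rho$ in total variation. By Liouville's theorem and conservation of energy, $\rho_N$ is invariant under the global flow $\Phi^N_t$ of

$$\partial_t^2u_N+(1-\Delta)^\alpha u_N+\pi_N\big((V*(\pi_Nu_N)^2)\,\pi_Nu_N\big)=0 .$$

### 1.2. Ergodic properties of the dynamics

We first record that the dynamics exists.

**Proposition 1.1.** *For every $T>0$, the trajectories $t\mapsto\Phi_t^N$ converge in $C([-T,T];\mathcal H)$, in $\mu$-probability. The limit $\Phi_t$ solves (1.1), preserves $\rho$, and satisfies $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost everywhere.*

Our main result is the following.

**Theorem 1.2.** *For each $\beta\in(0,1]$ there is $\alpha_0>1$ with the following property. If $1<\alpha<\alpha_0$ and $V$ satisfies (1.2), then $(\Phi_t,\rho)$ is weakly mixing. That is, if $f\in L^2(\rho)$, $\nu\in\mathbb R$ and $f\circ\Phi_t=e^{i\nu t}f$ for all $t$, then $f$ is constant. In particular, the flow is ergodic.*

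**Corollary 1.3.** *Under these assumptions, the following hold.*

(i) *For $F\in L^1(\rho)$, we have $\frac1T\int_0^TF\circ\Phi_t\,dt\to\int F\,d\rho$ almost surely. Every measurable conserved quantity is almost surely constant.*

(ii) *For every probability measure $\mu'\ll\mu$ and every bounded measurable $F$,*
$$\frac1T\int_0^T\Big|\int F\circ\Phi_t\,d\mu'-\int F\,d\rho\Big|\,dt\to0 .$$

(iii) *Almost surely, no Fourier coefficient $t\mapsto\widehat u(t,n)$ is almost periodic.*

**Remark 1.4.** The number $\alpha_0$ does not depend on the size of $V$, so by scaling the theorem holds at every temperature. For $V=0$, the phase space is filled with invariant tori carrying almost periodic motion. By (iii), the union of all such tori has Gibbs measure zero for an arbitrarily weak interaction. The effect is infinite-dimensional: each truncated flow conserves its energy and is not ergodic, whereas the energy of (1.1) is almost surely infinite.

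**Remark 1.5.** Invariance of Gibbs measures is known for fractional wave equations [8, 15, 19], for Hartree wave equations on $\mathbb T^3$ [5, 18], and for the cubic wave equation on $\mathbb T^3$ [6]. The ergodicity results we know of use one of two mechanisms. One is external noise with damping, as in Tolomeo [20]. The other is an unbounded domain, as in McKean [17], in Jakšić and Pillet [13] for a system coupled to a linear field, and in the recent work of Zhang and Liu [21] on KdV on the line. Neither is available for (1.1), whose linear part has discrete spectrum.

**Remark 1.6.** On $\mathbb T^d$, the modes of frequency $K$ contribute to $\sigma_q(t)$ a random force of variance $K^{d-4\alpha}$, a fixed proportion of which lies at time frequencies $|\lambda|\lesssim K^{\alpha-1}$. We need finite total variance, a growing bandwidth, and an intensity $K^{d+1-5\alpha}$ that decays very slowly. This leads to $d=4$ and $\alpha$ slightly above $1$. We have not optimized $\alpha_0$, and we do not prove strong mixing. Ergodicity for the power nonlinearities on $\mathbb T^2$ studied in [8] remains open.

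Let us describe the proof. We show that the force coming from frequency $K$ is almost unpredictable, given the history of the potential $V*u^2$ over a long time. The low modes may be chaotic, so no polynomially small perturbation of this history can be ignored. We therefore construct a vector field on the high modes which changes the future force and leaves the past potential unchanged, and we integrate by parts along it. Doing this in both time directions shows that every eigenfunction satisfies a Kubo–Martin–Schwinger (KMS) identity for the observables $\sigma_q$. Letting $q\to\infty$ in this identity forces the eigenfunction to be constant.

**Remark 1.7.** Several of these ideas have precedents. Baths of oscillators go back to Ford, Kac and Mazur [9]. The principle that stability implies the KMS condition appears in [1, 10], and Ammari and Sohinger [2] characterized Gibbs measures of Hamiltonian PDEs by that condition. The comparison of forward and backward martingales is modelled on Lyons and Zheng [16]. Integration by parts along the solution of a control problem is a standard device of Malliavin calculus; see [11]. The construction of the flow starts from the first order expansion of [4, 7].

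### 1.3. Organisation of the paper

Section 2 collects the tools, and Section 3 proves Proposition 1.1. In Section 4 we deduce Theorem 1.2 from a conditional integration by parts formula, Proposition 4.4, which is proved in Section 5. Two deterministic lemmas are proved in Appendix A.

## 2. Deterministic and stochastic preliminaries

### 2.1. Deterministic estimates

Let $\mathcal IF(t)=\int_0^t\langle\nabla\rangle^{-\alpha}\sin((t-s)\langle\nabla\rangle^\alpha)F(s)\,ds$. This operator gains $\alpha>1$ derivatives. For $s\in\{0,1\}$ we have

$$\|\phi F\|_{H^{-s}}\lesssim\|\phi\|_{H^4}\|F\|_{H^{-s}},\qquad\|V*(FF')\|_{H^4}\lesssim\|F\|_{H^{-s}}\|F'\|_{H^s}. \tag{2.1}$$

These follow from $\sum\langle q\rangle|\widehat\phi(q)|\lesssim\|\phi\|_{H^4}$ and from the smoothness of $V$.

**Lemma 2.1.** *Let $M$ be large, let $0<|q|\le M^{1/4}$, and let $I$ be an interval with $M^{-1/4}\le|I|\le1$.*

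(i) *If $I\subset[-\frac14M^{\alpha-1},\frac14M^{\alpha-1}]$, there are $\gtrsim|I||q|^{-1}M^{5-\alpha}$ points $n\in\mathbb Z^4$ with $|n|\sim M$ and $\omega_n-\omega_{q-n}\in I$.*

(ii) *If $I\subset[M^\alpha,M^\alpha+1]$, there are $\gtrsim|I|M^{4-\alpha}$ points $n\in\mathbb Z^4$ with $|n|\sim M$ and $\omega_n+\omega_{q-n}\in I$.*

The mean response of $V*u^2$ to a potential $\phi$ is described by the operator

$$\widehat{\mathcal K_N\phi}(t,q)=\widehat V(q)\int_0^t(c^N_q)'(t-s)\widehat\phi(s,q)\,ds,\qquad c_q^N(t)=\sum_{|n|,|q-n|\le N}\frac{\cos\omega_nt\,\cos\omega_{q-n}t}{\omega_n^2\omega_{q-n}^2}.$$

**Lemma 2.2.** *For $\kappa\ge1$, consider the norm $\|e^{-\kappa t}\phi\|_{L^2(\mathbb R_+;H^4)}$. The operators $\mathcal K_N$ converge in the corresponding operator norm. The limit satisfies $\|\mathcal K\|\lesssim\kappa^{-c}$ for some $c=c(\alpha)>0$.*

### 2.2. Linear vector fields and stochastic objects

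For $k=(n,\pm)\in\mathbb Z^4\times\{\pm\}$ put

$$n_k=n,\quad\omega_k=\omega_n,\quad\lambda_k=\pm\omega_n,\quad\bar k=(-n,\mp),\quad a_k=\frac{\omega_n\widehat u(n)\mp i\widehat v(n)}{\sqrt2},$$

and let $\Omega_{kl}=\lambda_k+\lambda_l$. Then $\overline{a_k}=a_{\bar k}$ and $\mathbb E_\mu[a_ka_l]=\delta_{l\bar k}$. The linear solution is

$$z=\sum_ka_kz_k,\qquad z_k=(\sqrt2\,\omega_k)^{-1}e^{i\lambda_kt}e_{n_k}.$$

Let $\partial_k$ be the Wirtinger derivative in $a_k$. A *linear field* is a finite sum $Z=\sum\Theta_{kl}a_{\bar l}\partial_k$ in which $\Theta$ has at most one nonzero entry in each row and column, and $n_k+n_l\ne0$ on its support. The conjugate $\overline Z$ is again a linear field. We set $\eta(Z)=\sum\Theta_{kl}a_{\bar k}a_{\bar l}$, and we write $\|\Theta\|_s$ for the $\ell^s$ norm of the entries.

**Lemma 2.3.** *We have $\mathbb E_\mu[ZF]=\mathbb E_\mu[\eta(Z)F]$ whenever $F$ is locally Lipschitz in the variables of $Z$ and $F,ZF\in L^2(\mu)$. If $P$ is a Hilbert-valued element of the first or second Wiener chaos, then for $r<\infty$*

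$$\|ZP-\mathbb E_\mu ZP\|_{L^r(\mu)}\lesssim\|\Theta\|_\infty\|P\|_{L^2(\mu)},\qquad\|ZP\|_{L^r(\mu)}\lesssim\|\Theta\|_2\|P\|_{L^2(\mu)}.$$

*Proof.* The identity follows from $\mathbb E_\mu[\partial_kF]=\mathbb E_\mu[a_{\bar k}F]$. The field $Z$ acts on the first chaos with norm $\|\Theta\|_\infty$. The Leibniz rule and hypercontractivity then give the first bound. The second follows from the first and $\mathbb E_\mu ZP=\mathbb E_\mu[\eta(Z)P]$. ∎

Let $\phi^0=V*z^2$. Let $\mathcal R(t,s)$ be the operator on $H^4$ with Fourier matrix

$$\mathcal R_{qp}(t,s)=-2\widehat V(q)\sum_n\frac{\sin((t-s)\omega_n)}{\omega_n}:\!\widehat z(t,q-n)\,\widehat z(s,n-p)\!:, \tag{2.2}$$

and put $\mathcal R\phi(t)=\int_0^t\mathcal R(t,s)\phi(s)\,ds$. The enhanced data set is $\Xi=(\vec u(0),\phi^0,\mathcal R)$, with norm

$$\|\Xi\|_T=\|\vec u(0)\|_{\mathcal H}+\|\phi^0\|_{L^2([0,T];H^4)}+\|\mathcal R\|_{L^4([0,T]^2;HS)}.$$

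Here $HS$ is the Hilbert–Schmidt norm on $H^4$. Define $\Xi_N$ in the same way from $\pi_Nz$, with the additional restriction $|n|\le N$ in (2.2). Separating the expectation gives

$$-2V*\big(\pi_Nz\cdot\pi_N\mathcal I(\phi\,\pi_Nz)\big)=\mathcal K_N\phi+\mathcal R_N\phi. \tag{2.3}$$

**Lemma 2.4.** *For $T\ge1$ and $r<\infty$, the norm $\|\Xi\|_T$ is $O(T^{1/2})$ in $L^r(\mu)$, and $\|\Xi_N-\Xi\|_T\to0$ in $L^r(\mu)$.*

*Proof.* Since $\sum\omega_n^{-4}<\infty$, we have $\mathbb E_\mu|\mathcal R_{qp}(t,s)|^2\lesssim\widehat V(q)^2$. Moreover $\|\mathcal R\|_{HS}^2=\sum\langle q\rangle^8\langle p\rangle^{-8}|\mathcal R_{qp}|^2$. The claims follow from this bound, (1.3), hypercontractivity and dominated convergence. ∎

## 3. Construction of the invariant dynamics

We work on $[0,T]$ with $T\ge1$. Everything applies equally on $[-T,0]$. Write $u=z+w$ and $\phi=V*u^2$. In view of (2.3), the equation for $x=(\phi,w)$ is $x=\mathcal G(x)$, where

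$$\mathcal G_1=\phi^0+\mathcal K\phi+\mathcal R\phi+V*\big(w^2-2z\,\mathcal I(\phi w)\big),\qquad\mathcal G_2=-\mathcal I\big(\phi(z+w)\big).$$

On $L^2H^4\times CL^2$ we use the norms

$$\|x\|=\|\phi\|_{L^2H^4}+\|w\|_{L^\infty L^2},\qquad\|x\|_\kappa=\|e^{-\kappa t}\phi\|_{L^2H^4}+\kappa^{1/4}\|e^{-\kappa t}w\|_{L^\infty L^2}.$$

By (2.1), $\mathcal G$ is a continuous polynomial map of $(\Xi,x)$.

**Lemma 3.1.** *Let $A,\kappa\ge1$. If $\|\Xi\|_T,\|x\|,\|x'\|\le A$, then*

$$\|\mathcal G(x)-\mathcal G(x')\|_\kappa\lesssim(\kappa^{-c}+A^2T\kappa^{-1/4})\|x-x'\|_\kappa .$$

*The same holds on every interval $[0,T']$ with $T'\le T$.*

*Proof.* The term $\mathcal K$ is covered by Lemma 2.2. By Hölder's inequality, $\mathcal R$ has weighted operator norm $\lesssim A(T/\kappa)^{1/4}$. By (2.1) and Cauchy–Schwarz, for $s\in\{0,1\}$,

$$\|e^{-\kappa t}\mathcal I(\phi F)\|_{L^\infty H^{1-s}}\lesssim\kappa^{-1/2}\|e^{-\kappa t}\phi\|_{L^2H^4}\|F\|_{L^\infty H^{-s}}.$$

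The weight may be placed on $F$ instead of $\phi$. Hence the terms $\mathcal G_2$, $V*(z\mathcal I(\phi w))$ and $V*w^2$ have Lipschitz constants $\lesssim A\kappa^{-1/4}$, $A^2T^{1/2}\kappa^{-1/2}$ and $AT^{1/2}\kappa^{-1/4}$, respectively. ∎

Taking $\kappa$ to be a large multiple of $A^8T^4$, we obtain under the same hypotheses

$$\|x-x'\|\le e^{O(A^8T^5)}\big\|(x-\mathcal G(x))-(x'-\mathcal G(x'))\big\|. \tag{3.1}$$

In particular, $\mathcal G$ has at most one fixed point.

*Proof of Proposition 1.1.* Let $\phi_N=V*(\pi_Nu_N)^2$, $w_N=u_N-z$ and $x_N=(\phi_N,w_N)$. By invariance, $\|\phi_N\|_{L^2H^4}$ and $\|u_N\|_{L^2H^{-1}}$ are $O(T^{1/2})$ in every $L^r(\rho_N)$. By Duhamel's formula, their product bounds $\|w_N\|_{L^\infty L^2}$. Since $\rho_N\to\rho$ in total variation and $\mu\ll\rho$, the norms $\|x_N\|$ are bounded in $\mu$-probability.

The pair $x_N$ is a fixed point of $\mathcal G$ with $\Xi,\mathcal K,\mathcal I$ replaced by $\Xi_N,\mathcal K_N,\pi_N\mathcal I$. The bounds above use only one derivative of the smoothing of $\mathcal I$, so $(1-\pi_N)\mathcal I$ contributes a factor $N^{1-\alpha}$. With Lemmas 2.2 and 2.4, this gives $x_N-\mathcal G(x_N)\to0$ in probability. By (3.1), $x_N$ converges in probability to a fixed point $x=(\phi,w)$, and

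$$\|\phi\|_{L^2H^4}=O(T^{1/2}),\qquad\|x\|=O(T)\qquad\text{in every }L^r(\rho). \tag{3.2}$$

Duhamel's formula gives convergence of $\vec u_N$ in $C\mathcal H$, and the limit solves the linear equation with potential $\phi$.

Invariance passes to the limit, because $\rho_N\to\rho$ in total variation. The group law does too, by invariance and Lusin's theorem. Finally, $\sigma_q(\pi_Nu_N(t))-\sigma_q(\pi_Mu_N(t))$ tends to zero in $L^2(\rho_N)$ as $M\to\infty$, uniformly in $N\ge M$. Hence $\widehat\phi(t,q)=\widehat V(q)\,\sigma_q\circ\Phi_t$, and (1.1) holds. ∎

A *cylindrical polynomial* is a polynomial in finitely many $a_k$. For such a function $G$ we have $G\circ\Phi_t-G=\int_0^t(LG)\circ\Phi_s\,ds$, where

$$L=\sum_ki\lambda_ka_k\partial_k+\sum_{p\ne0}\widehat V(p)\sigma_pX_p,\qquad X_p=-\sum_n\widehat u(n-p)\frac{\partial}{\partial\widehat v(n)}.$$

Note that

$$X_pa_k=\frac{i\lambda_k}{\sqrt2\,\omega_k}\,\widehat u(n_k-p). \tag{3.3}$$

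Since trajectories are continuous, the group $F\mapsto F\circ\Phi_t$ is strongly continuous on $L^2(\rho)$.

## 4. Weak mixing

From now on $\mathbb E$ denotes expectation under $\rho$. Let $f\circ\Phi_t=e^{i\nu t}f$. Replacing $f$ by $f/(1+|f|)$, we may assume that $|f|\le1$. For every cylindrical polynomial $G$,

$$\mathbb E[f(L+i\nu)G]=0. \tag{4.1}$$

The main step is the following KMS identity.

**Proposition 4.1.** *If $\alpha_0$ is close enough to $1$, then for every $q\ne0$ and every cylindrical polynomial $G$,*

$$\mathbb E[fX_qG]=\tfrac12\,\mathbb E[f\sigma_{-q}(L+i\nu)G]. \tag{4.2}$$

### 4.1. Proof of Theorem 1.2 and Corollary 1.3

Fix $n$ and $G$, and write $m=q-n$. Apply (4.2) to $\omega_m^2\widehat u(m)G$ and average over $N<|q|\le2N$. We denote this average by $\operatorname{av}$.

For fixed $n'$, the variable $\operatorname{av}\omega_m^2\widehat u(m)\widehat u(n'-q)$ has $\mu$-mean $\delta_{nn'}$ and variance $O(N^{-4})$. So the left side tends to $-\mathbb E[f\,\partial G/\partial\widehat v(n)]$. The right side equals

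$$\tfrac12\mathbb E\big[fU_N(L+i\nu)G\big]+\tfrac12\mathbb E[fU'_NG],$$

where $U_N=\operatorname{av}\omega_m^2\widehat u(m)\sigma_{-q}$ and $U_N'=\operatorname{av}\omega_m^2\widehat v(m)\sigma_{-q}$.

By Wick's formula, $U_N-2\widehat u(-n)$ and $U_N'$ lie in the third chaos. By (1.3), their squared $L^2(\mu)$ norms are respectively

$$\lesssim N^{-4}N^{2\alpha}N^{4-4\alpha}=N^{-2\alpha}\qquad\text{and}\qquad\lesssim N^{-4}N^{4\alpha}N^{4-4\alpha}=1 .$$

For large $N$, $U'_N$ is orthogonal to any given cylindrical polynomial. Thus $U_N'\rightharpoonup0$ in $L^2(\mu)$, and we obtain

$$-\mathbb E\Big[f\frac{\partial G}{\partial\widehat v(n)}\Big]=\mathbb E[f\,\widehat u(-n)(L+i\nu)G]=-\mathbb E[f\,\widehat v(-n)G].$$

The last equality is (4.1) for $\widehat u(-n)G$.

Let $u_j,v_j$ be the coordinates in the real orthonormal trigonometric basis, with frequencies $\omega_j$. We have shown that $\mathbb E_\mu[fe^{-W}(v_j-\partial_{v_j})G]=0$ for all $j$ and $G$. So $fe^{-W}$ is orthogonal to every Hermite monomial containing some $v_j$. Hence $f$ depends only on $u$.

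If $F$ is a cylindrical polynomial in $u$, then $LF$ is odd in $v$, and (4.1) gives $\nu\,\mathbb E[fF]=0$. We may therefore assume $\nu=0$. Now (4.1) for $v_jF$ reads

$$\mathbb E_\mu\big[fe^{-W}\big(\partial_{u_j}F-(\omega_j^2u_j+\partial_{u_j}W)F\big)\big]=0 .$$

Polynomials are dense in the Gaussian Sobolev space. So this identity extends to $F=F_1F_2$, where $F_1\in C_c^\infty$ depends on $u_1,\dots,u_N$ and $F_2$ is a polynomial in the other coordinates.

For almost every value of the other coordinates, $W$ is a polynomial in $u_1,\dots,u_N$. The identity then says that $\partial_{u_j}f=0$ in the sense of distributions for $j\le N$. Thus $f$ is tail measurable, and it is constant by Kolmogorov's zero–one law. This proves Theorem 1.2.

Parts (i) and (ii) of Corollary 1.3 follow from Birkhoff's theorem and from the Cesàro characterization of weak mixing. For (iii), Birkhoff's theorem shows that the time autocorrelation of $\widehat u(\cdot,n)$ almost surely equals $\mathcal C(s)=\mathbb E[\widehat u(s,n)\overline{\widehat u(0,n)}]$ at all rational $s$. If such a path were almost periodic, then $\mathcal C$ would be almost periodic. But $\mathcal C(0)>0$, while $|\mathcal C|$ has Cesàro mean zero by weak mixing and $\mathbb E\,\widehat u(0,n)=0$. This is impossible. ∎

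### 4.2. The force exerted by the high frequencies

Fix $q$ and $G$. For a large integer $R$, set

$$\tau=R^{-1},\qquad T=R^{14},\qquad K=(4R^2)^{1/(\alpha-1)}.$$

An exponent $C$, as in $R^C$, will depend only on $\beta$. Implicit multiplicative constants may depend on $\alpha,V,q,G$ and on the integrability exponent $r$.

We write $F\approx F'$ if $\|F-F'\|_{L^r(\rho)}\lesssim R^CK^{-1/10}$ for every $r<\infty$. Only finitely many exponents $C$ occur. **We choose $\alpha_0$ so close to $1$ that $R^CK^{-1/10}\to0$ for each of them.** An event is *rare* if its probability is $O(R^{-j})$ for every $j$. We also fix a smooth cutoff $\zeta$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

A *packet* with momentum $p\ne0$, cell $I\subset\mathbb R$ and scale $M$ is a finite set $S$ of pairs $(k,l)$, all with the same pair of signs, such that

$$n_k+n_l=p,\qquad\Omega_{kl}\in I,\qquad|n_k|\sim|n_l|\sim M.$$

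To a packet we attach

$$Z_S=\frac1{|S|}\sum_S\omega_k\omega_l\,a_{\bar l}\partial_k,\qquad\eta_S=\eta(Z_S),\qquad h_S(t)=\frac1{|S|}\sum_Se^{i\Omega_{kl}t}.$$

For $p'\ne0$, direct differentiation gives

$$Z_S\big(\sigma_{p'}(z(t))\big)=\delta_{pp'}h_S(t)+\frac1{|S|}\sum_{(k,l)\in S}\ \sum_{l':\,n_k+n_{l'}=p'}\frac{\omega_l}{\omega_{l'}}:\!a_{\bar l}a_{l'}\!:e^{i\Omega_{kl'}t}. \tag{4.3}$$

We now combine packets so that the first term is a short pulse. Let $\chi(t)=R\chi_0(Rt)$, where $\chi_0\in C_c^\infty((0,1))$ is nonnegative with integral $1$. For functions of time we write $\chi(t)=\int\widetilde\chi(\lambda)e^{i\lambda t}d\lambda$.

Partition $[-R^2,R^2)$ into cells $I$ of length $\gamma_0=1/\lceil K^{1/10}\rceil$. Lemma 2.1(i) provides packets $S_I$ with opposite signs, momentum $q$, scale $K$ and $|S_I|\gtrsim\gamma_0K^4R^{-2}$. For these packets $\mathbb E_\mu|\eta_S|^2\sim K^{4\alpha}/|S|$, and deleting one pair changes this quantity by a factor $1+O(|S|^{-1})$. By deleting pairs we can therefore arrange that

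$$|S_I|\sim\gamma_0K^4R^{-2},\qquad\mathbb E_\mu|\eta_{S_I}|^2=\mathfrak m\,(1+O(K^{-1})),$$

where $\mathfrak m\sim R^{10}/\gamma_0$ does not depend on $I$.

Put $c_I=\int_I\widetilde\chi$, $Z_0=\sum_Ic_IZ_{S_I}$ and $h=\sum_Ic_Ih_{S_I}$. The coefficients $\Theta$ of $Z_0$ satisfy

$$\|\Theta\|_\infty\lesssim R^6K^{-2},\qquad\|\Theta\|_2\lesssim R^6,\qquad\|\Theta\|_1\lesssim R^6K^2. \tag{4.4}$$

Let $Z_t$ be the linear field with coefficients $\Theta_{kl}e^{i\Omega_{kl}t}$, and let $\eta_t=\eta(Z_t)$. Since the cells have length $\gamma_0$ and $\widetilde\chi$ decays rapidly beyond $|\lambda|\sim R$,

$$\sup_{|t|\le2T}\big(|h-\chi|+|h'-\chi'|\big)\approx0. \tag{4.5}$$

**Lemma 4.2.** (i) *For $t\in\{0,\tau\}$ and $1\le|m|\le T$, we have $Z_tW\approx0$ and $Z_t\overline{\eta_{t+m}}\approx0$.*

(ii) *Uniformly for $|t|,|t_0|\le T$,*

$$\eta_{t_0+t}\circ\Phi_t\approx\eta_{t_0}-\frac12\int_0^t\chi'(t_0+s)\,\widehat\phi(s,-q)\,ds. \tag{4.6}$$

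*Proof.* (i) By Lemma 2.3 and (4.3)–(4.5), we have $Z_t\sigma_p\approx\delta_{pq}\chi(t)=0$, uniformly in $p$. This gives the first claim. Similarly,

$$Z_t\overline{\eta_{t+m}}\approx\sum|\Theta_{kl}|^2e^{-i\Omega_{kl}m}\approx\mathfrak m\gamma_0\int|\widetilde\chi(\lambda)|^2e^{-i\lambda m}d\lambda .$$

The integral vanishes because $\chi$ and $\chi(\cdot+m)$ have disjoint supports.

(ii) The linear part of $L$ cancels the explicit time dependence of $\eta$. Hence

$$\frac d{ds}(\eta_{t_0+s}\circ\Phi_s)=\sum_p\widehat\phi(s,p)\,(X_p\eta_{t_0+s})\circ\Phi_s .$$

By (3.3), $\mathbb E_\mu X_p(a_{\bar k}a_{\bar l})=-i\Omega_{kl}\,\delta_{p,-q}/(2\omega_k\omega_l)$ on the support of $\Theta$. Therefore $\mathbb E_\mu X_p\eta_t=-\frac12\delta_{p,-q}h'(t)$.

The centered part of $X_p\eta_t$ has coefficients $O(|\Theta_{kl}|\langle p\rangle^\alpha K^{-\alpha})$, so its moments are $O(R^6\langle p\rangle^\alpha K^{-\alpha})$. We conclude using invariance, the decay of $\widehat V$ and (4.5). ∎

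Call a function $P$ *regular* if it is locally Lipschitz in every finite set of coordinates and, for all $r<\infty$ and all linear fields $Z$ with coefficients $\Theta'$,

$$\|P\|_{L^r(\mu)}\lesssim R^C,\qquad\|ZP\|_{L^r(\mu)}\lesssim R^C\|\Theta'\|_2 .$$

The functions $G$, $\overline{\eta_t}$ and $e^{-W}$ are regular, and so are products of regular functions.

The next lemma says that $Z_0$ acts on the low modes at time $\tau$ like the vector field $\widehat V(q)X_q$.

**Lemma 4.3.** *There is a regular function $G_\tau\approx G\circ\Phi_\tau$ such that $Z_0G_\tau\to\widehat V(q)X_qG$ in $L^2(\mu)$ as $R\to\infty$.*

*Proof.* Let $A=1+\|\Xi\|_1$, and suppose that $A<3R^{1/20}$. Apply Lemma 3.1 on $[0,\tau]$ with $\kappa=R$. Since $\mathcal G(0)=(\phi^0,0)$, the map $\mathcal G$ contracts the ball $\|x\|_\kappa\le2A$, with a Lipschitz constant $\epsilon_R\to0$. Its fixed point is a $C^1$ function of $\Xi$. So is

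$$\vec u(\tau)=\mathcal S(\tau)\vec u(0)-\int_0^\tau\mathcal S(\tau-s)\big(0,\phi(z+w)\big)\,ds,$$

where $\mathcal S$ is the linear flow. By uniqueness, $\vec u(\tau)=\Phi_\tau$ almost surely on this event.

Set $G_\tau=\zeta(AR^{-1/20})\,G(\vec u(\tau))$. The event $A>R^{1/20}$ is rare. There is a polynomial $\mathsf q$, depending on $G$, such that $|G_\tau|\le\mathsf q(A)$ and the local Lipschitz constant of $G_\tau$ in $\Xi$ is at most $R\,\mathsf q(A)$. Applying Lemma 2.3 to the components of $\Xi$ at fixed times shows that $G_\tau$ is regular.

Next, by (2.2) and (4.4),

$$|\mathbb E_\mu Z_0\mathcal R_{p'p}|\lesssim\widehat V(p')\langle p'\rangle^\alpha K^{-3\alpha}\|\Theta\|_1\lesssim\widehat V(p')\langle p'\rangle^\alpha R^6K^{-1}.$$

With Lemma 2.3 and (4.3)–(4.5), this gives $Z_0\Xi\approx(0,\widehat V(q)\chi e_q,0)$.

Let $\dot x=(\dot\phi,\dot w)$ be the derivative of the fixed point in this last direction. Since $\|\chi\|_{L^2}\lesssim R^{1/2}$, the contraction estimate gives $\|\dot x-(\widehat V(q)\chi e_q,0)\|_\kappa\lesssim\epsilon_RR^{1/2}$. Consequently

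$$\|\dot\phi-\widehat V(q)\chi e_q\|_{L^1H^4}\lesssim\epsilon_R,\qquad\|\phi\dot w\|_{L^1L^2}+\|w\|_{L^\infty L^2}\lesssim AR^{-1/4}.$$

Thus, on each fixed Fourier mode, the derivative of $\vec u(\tau)$ equals $(0,-\widehat V(q)e_qu(0))+o(1)A^2$. On such a mode we also have $\vec u(\tau)=\vec u(0)+o(1)A^2$. The chain rule finishes the proof. ∎

The following proposition expresses the unpredictability of the force. It is proved in Section 5.

**Proposition 4.4.** *After adjoining an independent Gaussian vector to the probability space, there is a $\sigma$-field $\mathcal F$ with the following properties.*

(i) *Fix a cylindrical polynomial $G'$. Let $t\in[-T,0]$ and $\|\psi\|_{L^2}\le R^C$. Uniformly in $t$ and $\psi$, each of $G'\circ\Phi_t$ and $\int_{-T}^0\psi(s)\widehat\phi(s,-q)\,ds$ is $\approx$ to an $\mathcal F$-measurable variable bounded by $R^C$.*

(ii) *If $H$ is $\mathcal F$-measurable, $|H|\le R^C$, and $P$ is regular, then $\mathbb E[H\eta_0P]\approx\mathbb E[HZ_0P]$.*

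*The same holds, for another $\sigma$-field, with $[-T,0],\eta_0,Z_0$ replaced by $[0,T],\eta_\tau,Z_\tau$.*

No smoothness is required of $H$. This is why we need no information on the chaoticity of the flow.

### 4.3. Proof of Proposition 4.1

Put

$$D=\eta_0\,(G\circ\Phi_\tau)-\widehat V(q)X_qG,\qquad\Delta=Z_0G_\tau-\widehat V(q)X_qG.$$

Then $\|D\|_{L^2}\lesssim R^6$ and $\|\Delta\|_{L^2}=o(1)$.

Let $1\le m\le T$. By (4.6) with $t_0=-t=m$ and by Proposition 4.4(i),

$$\overline{D\circ\Phi_{-m}}\approx H_1\overline{\eta_m}+H_2,$$

where $H_1,H_2$ are $\mathcal F$-measurable and bounded by $R^C$. Apply Proposition 4.4(ii) with $P=G_\tau\overline{\eta_m}$ and with $P=G_\tau$. Since $Z_0\overline{\eta_m}\approx0$, we get

$$\mathbb E[D\,\overline{D\circ\Phi_{-m}}]\approx\mathbb E[\Delta\,\overline{D\circ\Phi_{-m}}]. \tag{4.7}$$

Let $B_j=\sum_{0\le m<j}e^{i\nu m}D\circ\Phi_m$ and $B=\max_{j\le T}\|B_j\|_{L^2}$. By invariance and (4.7), for $j<T$,

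$$\|B_{j+1}\|_{L^2}^2\le\|B_j\|_{L^2}^2+\|D\|_{L^2}^2+2\|\Delta\|_{L^2}B+o(1).$$

Summing gives $B^2\lesssim TR^{12}+o(T)B$. Since $T=R^{14}$, it follows that $B=o(T)$. The eigenvalue equation gives $\mathbb E[fB_T]=T\,\mathbb E[fD]$. Therefore

$$\mathbb E[f\eta_0\,(G\circ\Phi_\tau)]=\widehat V(q)\,\mathbb E[fX_qG]+o(1). \tag{4.8}$$

Now reverse the direction of time, and take $D'=\eta_\tau G$. For large $R$ we have $Z_\tau G=0$. We use (4.6) with $t_0=\tau-m$ and $t=m$, Lemma 4.2(i), and the second version of Proposition 4.4. As above, they give $\mathbb E[D'\,\overline{D'\circ\Phi_m}]\approx0$ for $1\le m\le T$. The same summation yields $\mathbb E[fD']=o(1)$. Composing with $\Phi_\tau$, we obtain

$$\mathbb E[f\,(\eta_\tau\circ\Phi_\tau)(G\circ\Phi_\tau)]=o(1). \tag{4.9}$$

Subtract (4.9) from (4.8), use (4.6) with $t_0=0$ and $t=\tau$, and divide by $\widehat V(q)>0$. This gives

$$\mathbb E[fX_qG]=\frac12\int_0^\tau\chi'(s)\Psi(s)\,ds+o(1),$$

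where

$$\Psi(s)=\mathbb E[f\,(\sigma_{-q}\circ\Phi_s)(G\circ\Phi_\tau)]=e^{-i\nu s}\,\mathbb E[f\sigma_{-q}\,(G\circ\Phi_{\tau-s})].$$

By strong continuity, $\Psi'(s)=-\mathbb E[f\sigma_{-q}(L+i\nu)G]+o(1)$ uniformly on $[0,\tau]$. We integrate by parts and let $R\to\infty$ to obtain (4.2). ∎

## 5. Integration by parts given the past

We prove Proposition 4.4 on $J=[-T,0]$. The proof on $[0,T]$ is the same. In that case the profile $\chi(\tau+\cdot)$ vanishes on the interval, and the unimodular factors $e^{i\Omega_{kl}\tau}$ affect none of the estimates.

Set $Q=T^{23/\beta}$.

### 5.1. The $\sigma$-field and the proof of part (i)

Divide $J$ into intervals $J_1,J_2,\dots$ of a small length $\delta$, numbered starting from time $0$. Let $\mathsf D\phi$ vanish on $J_1$, and on $J_i$ let it equal the average of $\pi_Q\phi$ over $J_{i-1}$. Let $\mathcal Y$ be the finite-dimensional space of real functions that are constant in time on each $J_i$ and have spatial frequencies $0<|p|\le Q$.

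For $y\in\mathcal Y$, let $w[y]$ solve the linear equation $w=-\mathcal I(y(z+w))$, and put $\Gamma(a,y)=\mathcal G_1(y,w[y])$. Thus $\Gamma$ is the potential generated by a wave moving in the *prescribed* potential $y$.

Let $\xi$ be an independent standard Gaussian vector in $\mathcal Y$, and let $\epsilon>0$. Define a random element $y\in\mathcal Y$ by

$$y=\mathsf D\Gamma(a,y)+\epsilon\xi. \tag{5.1}$$

On $J_i$, the term $\mathsf D\Gamma(a,y)$ depends on $y$ only through its values on $J_1,\dots,J_{i-1}$. So (5.1) has a unique solution, and the change of variables from $\epsilon\xi$ to $y$ preserves Lebesgue measure. If $a$ has law $\mu$, the joint law of $(a,y)$ is therefore

$$\mathsf p(a,y)\,d\mu(a)\,dy,\qquad\mathsf p(a,y)=\mathsf p_\epsilon\big(y-\mathsf D\Gamma(a,y)\big), \tag{5.2}$$

where $\mathsf p_\epsilon$ is the density of $\epsilon\xi$. Let $\mathcal F$ be generated by $y$ and the $a_k$ with $|n_k|\le Q^3$.

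By (1.2) and invariance, $\|(1-\pi_Q)\phi\|_{L^2H^4}$ has $L^2(\rho)$ norm $\lesssim e^{-c'T^{23}}$ for some $c'>0$. Choose $\delta$ and $\epsilon$ small enough, depending on $R$. Then by Lemma 2.4 and (3.2), outside a $\rho$-rare event,

$$\|\Xi\|_T,\ \|x\|\le T^2,\qquad\|\phi\|_{L^2H^4}\le T/2,\qquad\|(1-\mathsf D)\phi-\epsilon\xi\|_{L^2H^4}\le e^{-T^{22}}.$$

The operator $\mathsf D$ has norm at most $1$ with the weight $e^{-\kappa|t|}$. Hence (3.1) also holds for the map $(\mathsf D\mathcal G_1+\epsilon\xi,\mathcal G_2)$, whose fixed point is $(y,w[y])$. We apply it with $A=2T^2$ and use a continuity argument in the length of the interval. Outside the rare event, this gives

$$\|x-(y,w[y])\|\le e^{-T},\qquad\|y\|_{L^2H^4}\le T. \tag{5.3}$$

By Duhamel's formula, $\vec u$ is then within $e^{-T/2}$, in $C(J;\mathcal H)$, of the solution with potential $y$. The $j$-th Duhamel iterate of that solution has norm at most $Q^j\|\vec u(0)\|_{\mathcal H}/j!$ and moves frequencies by at most $jQ$. The data with $|n_k|>Q^3$ reach a fixed mode only through iterates with $j\ge Q^2/2$, which contribute $O(e^{-Q})$.

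Thus, outside the rare event, $\phi$ and each fixed mode of $\vec u$ are exponentially close to $\mathcal F$-measurable functions. Substitute these functions in the variables of part (i), and set the result to zero when its modulus exceeds $R^C$. The original variables obey moment bounds by invariance, so part (i) follows.

### 5.2. The effect of a packet on the potential

In this subsection $y\in\mathcal Y$ is a deterministic parameter with $\|y\|_{L^2H^4}\le T$, extended by zero outside $J$. All suprema in $y$ are over this ball, and moments are taken under $\mu$.

Let $Y$ be the Banach space of families $g=(g_p(t))_{0<|p|\le Q}$ of complex functions on $\mathbb R$ with

$$\|g\|_Y=\sum_p\int\langle\lambda\rangle^{3/5}|\widetilde g_p(\lambda)|\,d\lambda<\infty .$$

Let $\mathbf e_p$ be the coordinate vectors. Put $\vartheta_1(t)=\zeta(|t|/T)$ and $\vartheta=\vartheta_1^2$. For $|\lambda-\lambda'|\le1$,

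$$\|\vartheta\,(e^{i\lambda t}-e^{i\lambda't})\mathbf e_p\|_Y\lesssim T|\lambda-\lambda'|\langle\lambda\rangle^{3/5}. \tag{5.4}$$

Let $\Sigma=(\widehat\Gamma(p)/\widehat V(p))_{0<|p|\le Q}$. It is a quadratic polynomial in any finite set of the $a_k$, and

$$\partial_k\Sigma_p=2\sum_{l'}a_{l'}\,\widehat{u_ku_{l'}}(p). \tag{5.5}$$

Here $u_k=z_k-\mathcal I(yu_k)$. Formula (5.5) defines $\partial_k\Sigma$ for all real $t$.

We need a second family of packets, which we call *auxiliary*. Let $\Lambda=\lceil Q^{C_0}\rceil$, where the numerical constant $C_0\ge10$ is fixed below. Partition $\mathbb R$ into the cells $[jT^{-2},(j+1)T^{-2})$. For each such cell $I$ and each $0<|p|\le Q$, choose one packet $S$ as follows.

- If $I\subset[-\Lambda,\Lambda]$, use Lemma 2.1(i) at the scale $M=(4\Lambda)^{1/(\alpha-1)}$.
- Otherwise, use Lemma 2.1(ii) at the scale $M=\operatorname{dist}(0,I)^{1/\alpha}$, with both signs equal to the sign of $I$.

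For any packet $S$, let $p_S,I_S,M_S$ be its momentum, cell and scale. Let $\lambda_S$ be the center of its cell, and put $\mathsf w_S=\langle\lambda_S\rangle^{3/5}$. By the choice of $\alpha_0$ we have $K\ge\Lambda$. Since $\alpha\le1.01$, both the auxiliary packets and the packets $S_I$ of Section 4.2 satisfy

$$M_S\gtrsim\max(\Lambda,|\lambda_S|)^{0.99},\qquad|S|\ge M_S^{2.9},\qquad\text{and}\quad\mathsf w_S\sim M_S^{3\alpha/5}\ \text{ or }\ |S|\ge M_S^{3.8}. \tag{5.6}$$

For an auxiliary packet, the coefficients $\Theta_S$ of $Z_S$ also satisfy

$$\|\Theta_S\|_2\lesssim M_S^{2\alpha}|S|^{-1/2}\lesssim R^C\langle\lambda_S\rangle^{0.57}. \tag{5.7}$$

Indeed, the middle expression is $\lesssim\Lambda^{5/2}Q^{1/2}T$ for the first kind of packet, and $\le M_S^{0.57}$ for the second.

**Lemma 5.1.** *Let $S,S'$ be any of these packets, with scales $M,M'$. Put $F_S=\vartheta\,(Z_S\Sigma-h_S\mathbf e_{p_S})$. There is a numerical constant $C_1$ such that, for all large $C_0$ and all $r<\infty$,*

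$$\big\|\sup_y\|F_S\|_Y\big\|_{L^r}\lesssim Q^{C_1}M^{-1/6},\qquad\big\|\sup_y\|Z_{S'}F_S\|_Y\big\|_{L^r}\lesssim Q^{C_1}\mathsf w_SM^{-1/6}(M')^{-2/3}.$$

*The second bound also holds with $\overline{Z_{S'}}$ in place of $Z_{S'}$.*

*Proof.* In this proof, exponents $C$ are numerical and independent of $C_0$. Expand $u_k=\sum_ju_k^{(j)}$, where $u_k^{(0)}=z_k$ and $u_k^{(j)}=-\mathcal I(yu_k^{(j-1)})$. By (5.6), $\|\Theta_{S'}\|_\infty\lesssim(M')^{-0.88}$.

**Case 1. The term of order zero in $y$.** This is $\vartheta$ times the second term of (4.3). For each $p'$, it lies in the second chaos and has $L^2(\mu;H^{6/5}(\mathbb R))$ norm

$$\lesssim T^{1/2}M^{6\alpha/5}|S|^{-1/2}\lesssim T^{1/2}M^{-1/6}.$$

The $H^{6/5}$ norm controls each component of the $Y$ norm. This proves the first bound for this term. By Lemma 2.3, it also proves the second bound for the centered part of its derivative along $Z_{S'}$.

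The mean of that derivative receives contributions only when $\bar l$ and $l'$ form a pair of $S'$. This forces $M\sim M'$, and it leaves at most $2|S'|$ terms. Each has $Y$ norm $\lesssim|S|^{-1}|S'|^{-1}M^{2\alpha}M^{3\alpha/5}$. By the alternative in (5.6), the total is $\lesssim\mathsf w_SM^{-0.88}$, which suffices.

**Case 2. The terms of order $j\ge1$.** Consider

$$b^j_{kl'p}=\vartheta\sum_{j_1+j_2=j}\widehat{u_k^{(j_1)}u_{l'}^{(j_2)}}(p).$$

It vanishes unless $|n_k+n_{l'}|\le(j+1)Q$. In that case, all frequencies of the iterates involved lie within $3jQ$ of $\pm n_k$. Let $\omega_-$ and $\omega_+$ be the smallest and largest values of $\omega$ on that set.

We have $\|\widehat y\|_{L^1\ell^1}+\|\widehat y\|_{L^2\ell^1}\le Q$. By induction, the iterates of order $m\le j$ satisfy

$$\|\widehat u^{(m)}(t)\|_{\ell^1}\le\omega_-^{-m-1}Q^m/m!.$$

For $m\ge1$, each coefficient $\widehat u^{(m)}(t,n)$ is a sum of two terms $\omega_n^{-1}e^{\pm i\omega_nt}\varphi(t)$, with $\varphi(0)=0$ and $|\varphi'|\le|\widehat{yu^{(m-1)}}(n)|$. The Wiener norm $\|F\|_{\mathbb A}=\|\widetilde F\|_{L^1}$ is invariant under modulation and is controlled by the $H^1$ norm. Using the differential equation for $\widehat u^{(m)}$ to bound its second derivative, we obtain

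$$\|\vartheta_1\widehat u^{(m)}(n)\|_{\mathbb A}+\omega_+^{-2}\|\vartheta_1\widehat u^{(m)}(n)\|_{H^2}\le Q^{C(m+1)}\omega_-^{-m-1}/m!.$$

This also holds for $m=0$.

Now use the algebra property of $\mathbb A$, the bound $\|FF'\|_{H^2}\lesssim\|F\|_{H^2}\|F'\|_{\mathbb A}+\|F\|_{\mathbb A}\|F'\|_{H^2}$, and the interpolation inequality

$$\int\langle\lambda\rangle^{3/5}|\widetilde F|\,d\lambda\lesssim\|F\|_{\mathbb A}^{3/5}\|F\|_{H^2}^{2/5}.$$

At most $Q^{Cj}$ frequencies are involved, so

$$\sum_{l',p}\|b^j_{kl'p}\mathbf e_p\|_Y\le Q^{Cj}\omega_+^{4/5}\omega_-^{-j-2}/j!\le M^{4\alpha/5-2\alpha}(Q^C/M)^j. \tag{5.8}$$

To see the last inequality, distinguish two cases. If $6jQ\le|n_k|$, then $\omega_\pm\sim M^\alpha$. Otherwise $j!\ge(cM/Q)^j$, $\omega_-\ge1$ and $\omega_+M^{2\alpha}\le Q^{Cj}$.

For large $C_0$ we have $M\ge2Q^C$, and (5.8) can be summed over $j\ge1$. By (5.5), this part of $F_S$ is a series in the monomials $a_{\bar l}a_{l'}$. The bounds on its coefficients are uniform in $y$, and their sum is $\lesssim Q^CM^{4\alpha/5-1}\le Q^CM^{-1/6}$. Both claims now follow from the triangle inequality, since $\|Z_{S'}(a_{\bar l}a_{l'})\|_{L^r}\lesssim\|\Theta_{S'}\|_\infty$.

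Finally, $\overline{Z_{S'}}$ is the field of the conjugate packet, so the same proof applies to it. ∎

### 5.3. A field that preserves the past, and the proof of part (ii)

Fix an integer $\Lambda_\infty>\Lambda$, which will tend to infinity. Sums over $S$ now run over the finitely many auxiliary packets with cells in $[-\Lambda_\infty,\Lambda_\infty]$. All bounds are uniform in $\Lambda_\infty$.

Let $\Pi$ be the projection of $Y$ onto the time frequencies $|\lambda|\le\Lambda_\infty$. For $g\in Y$ define

$$c_S(g)=\int_{I_S}\widetilde g_{p_S}\,d\lambda,\qquad\mathcal Eg=\vartheta\Big(\sum_Sc_S(g)Z_S\Sigma-\Pi g\Big).$$

Then $\sum_S\mathsf w_S|c_S(g)|\lesssim\|g\|_Y$. By (5.4),

$$\mathsf e:=\sup_y\|\mathcal E\|_{Y\to Y}\lesssim T^{-1}+\sup_S\sup_y\|F_S\|_Y .$$

There are $O(Q^4T^2)$ packets for each unit interval of time frequencies. We bound the supremum over $S$ by an $\ell^r$ sum with $r\ge100$. Lemma 5.1 and (5.6) then give $\|\mathsf e\|_{L^r}\lesssim T^{-1}+Q^{C_1+1}\Lambda^{-1/7}$. We fix $C_0$ so large that this is $\lesssim T^{-1}$. The event $\{\mathsf e\ge1/4\}$ is then $\mu$-rare. In the same way, for every packet $S'$,

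$$\big\|\sup_y\|Z_{S'}\mathcal E\|\big\|_{L^r}+\big\|\sup_y\|\overline{Z_{S'}}\mathcal E\|\big\|_{L^r}\lesssim R^CM_{S'}^{-2/3}. \tag{5.9}$$

The unwanted effect of $Z_0$ on the potential is

$$g_0=\vartheta\,(Z_0\Sigma-\chi\mathbf e_q)=\sum_Ic_IF_{S_I}+\vartheta\,(h-\chi)\mathbf e_q .$$

By Lemma 5.1 and (5.4),

$$\big\|\sup_y\|g_0\|_Y\big\|_{L^r}\lesssim R^CK^{-1/10},\qquad\big\|\sup_y\|Z_Sg_0\|_Y\big\|_{L^r}\lesssim R^CK^{-1/6}M_S^{-2/3}. \tag{5.10}$$

On $\{\mathsf e<1\}$ define

$$g=-(1+\mathcal E)^{-1}g_0,\qquad c_S=c_S(g),\qquad Z=Z_0+\sum_Sc_SZ_S.$$

On $J$ we have $\vartheta=1$ and $\chi=0$. Therefore

$$Z\Sigma=g_0+\mathcal Eg+\Pi g=(\Pi-1)g\qquad\text{on }J. \tag{5.11}$$

If $\mathsf e\le1/2$, the right side is uniformly $O(\Lambda_\infty^{-3/5}\|g_0\|_Y)$.

We can now prove part (ii). By (5.3), we may assume that $H=0$ when $\|y\|_{L^2H^4}>T$. Since $Z_0W\approx0$, we may replace $P$ by the regular function $Pe^{-W}$ and prove the identity under the law (5.2). Expectations below refer to this law.

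Put $\zeta_*=\zeta(4\mathsf e)$. This function does not depend on $y$, and it is locally Lipschitz in the variables of $Z$. For fixed $y$, the field $Z$ does not act on $H$, because all its frequencies exceed $Q^3$. Apply Lemma 2.3 to each term of $Z$ at fixed $y$, and then integrate in $y$. We obtain

$$\begin{aligned}\mathbb E[H\zeta_*(\eta_0P-Z_0P)]={}&\mathbb E\Big[H\zeta_*\sum_Sc_S(Z_SP-\eta_SP)\Big]+\mathbb E\Big[H\zeta_*P\sum_SZ_Sc_S\Big]\\&+\mathbb E[HP\,Z\zeta_*]+\mathbb E[H\zeta_*P\,Z\log\mathsf p].\end{aligned} \tag{5.12}$$

We estimate the four terms on the right.

*First term.* By (5.7) and the regularity of $P$,

$$\|\mathsf w_S^{-1}(Z_SP-\eta_SP)\|_{L^r}\lesssim R^C\langle\lambda_S\rangle^{-0.03}.$$

Taking an $\ell^r$ sum with $r\ge100$, we see that the supremum of these variables over $S$ has moments $O(R^C)$. On the support of $\zeta_*$ we have $\sum_S\mathsf w_S|c_S|\lesssim\|g_0\|_Y$. So the term is $\approx0$ by (5.10).

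*Second term.* We have

$$Z_Sg=-(1+\mathcal E)^{-1}\big(Z_Sg_0+(Z_S\mathcal E)g\big),\qquad|Z_Sc_S|\lesssim\mathsf w_S^{-1}\|Z_Sg\|_Y.$$

By (5.9) and (5.10), the term is $\lesssim R^CK^{-1/10}\sum_S\mathsf w_S^{-1}M_S^{-2/3}$. By (5.6), the last sum is $\lesssim\sum_S\langle\lambda_S\rangle^{-1.26}\lesssim R^C$.

*Third term.* The function $Z\zeta_*$ is supported on a rare event. Its moments are $O(R^C)$, by (5.9), (5.10) and the same sum. So this term is $\approx0$.

*Fourth term.* By (5.2) and (5.11), on the support of $\zeta_*$,

$$|Z\log\mathsf p|\le C(R,\delta,\epsilon)\,|\xi|\,\Lambda_\infty^{-3/5}\|g_0\|_Y.$$

This term tends to zero as $\Lambda_\infty\to\infty$, with $R,\delta,\epsilon$ fixed.

Finally, $\zeta_*=1$ outside a rare event, so it can be removed from the left side of (5.12). This proves Proposition 4.4, and with it Theorem 1.2. ∎

## Appendix A. Proof of Lemmas 2.1 and 2.2

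*Proof of Lemma 2.1.* (i) If $|x|\sim M$ and $n$ is a lattice point nearest to $x$, then

$$\omega_n-\omega_{q-n}=\alpha|x|^{\alpha-2}x\cdot q+O(|q|^2M^{\alpha-2}),$$

and the error is $o(|I|)$. For each radius $|x|\in[M,2M]$, the directions for which the main term lies in the middle half of $I$ have measure $\gtrsim|I||q|^{-1}M^{1-\alpha}$. Covering the resulting set by unit cubes gives the claim.

(ii) For $|n|\sim M$ we have $\omega_n+\omega_{q-n}=2|n-q/2|^\alpha+o(|I|)$. It therefore suffices to count lattice points in a spherical shell of radius $\sim M$ and thickness $\sim|I|M^{1-\alpha}$. A ball of radius $s\ge1$ in $\mathbb R^4$ contains $\frac{\pi^2}2s^4+O(s^{12/5})$ lattice points, uniformly in its center. This is the classical Poisson summation estimate; see [12]. The shell has volume $\sim|I|M^{4-\alpha}\ge M^{2.74}$, which dominates the error. ∎

*Proof of Lemma 2.2.* Write $c_q^\infty(t)=\int e^{i\lambda t}\,dm_q(\lambda)$. The finite positive measure $m_q$ has an atom of mass $\frac14\omega_n^{-2}\omega_{q-n}^{-2}$ at each point $\pm\omega_n\pm\omega_{q-n}$. We claim that

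$$m_q([j,j+1])\lesssim\langle q\rangle^6\langle j\rangle^{-1-c_1},\qquad c_1=3(\alpha-1)/\alpha. \tag{A.1}$$

The atoms with $|n|\le10|q|$ have total mass $O(1)$ and satisfy $|\lambda|\lesssim|q|^\alpha$, so they obey (A.1). Consider now a dyadic range $|n|\sim M$ with $|n|>10|q|$. There each atom has mass $\sim M^{-4\alpha}$.

The sum $\omega_n+\omega_{q-n}$ has size $M^\alpha$. It is monotone in the largest coordinate of $n$, with slope $\gtrsim1$ in modulus. So a unit interval receives $O(M^3)$ atoms, of total mass $\lesssim M^{3-4\alpha}\sim\langle j\rangle^{-1-c_1}$.

The difference $\omega_n-\omega_{q-n}$ is $O(|q|M^{\alpha-1})$. By strict convexity of $\langle\cdot\rangle^\alpha$, it increases by $\gtrsim M^{\alpha-2}$ at each step along a progression $n+\mathbb Zq$. The range meets $O(|q|M^3)$ such progressions. So a unit interval receives mass $\lesssim|q|M^{5-5\alpha}$. Summing over the dyadic $M$ with $|q|M^{\alpha-1}\gtrsim\langle j\rangle$ gives $O(|q|^6\langle j\rangle^{-5})$. This proves (A.1).

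By Plancherel's theorem for the Laplace transform, the norm of $\mathcal K_N$ is at most

$$\sup_q\sup_{s\in\mathbb R}\widehat V(q)\int\frac{|\lambda|\,dm_q(\lambda)}{|\kappa+i(s-\lambda)|}\lesssim\sup_s\sum_j\frac{\langle j\rangle^{-c_1}}{\kappa+|s-j|}\lesssim\kappa^{-c_1/2}.$$

The last step is Hölder's inequality. The atoms omitted from $c_q^N$ have total mass $o(1)$ as $N\to\infty$, uniformly in $q$. Interpolating this bound with (A.1) and repeating the estimate shows that $\mathcal K_N$ is a Cauchy sequence. ∎

## References

1. M. Aizenman, G. Gallavotti, S. Goldstein, J. L. Lebowitz, *Stability and equilibrium states of infinite classical systems*, Comm. Math. Phys. 48 (1976).
2. Z. Ammari, V. Sohinger, *Gibbs measures as unique KMS equilibrium states of nonlinear Hamiltonian PDEs*, arXiv:2102.12202.
3. J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. 166 (1994).
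4. J. Bourgain, *Invariant measures for the 2D-defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 176 (1996).
5. B. Bringmann, *Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: Dynamics*, J. Eur. Math. Soc. 26 (2024).
6. B. Bringmann, Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation*, Invent. Math. 236 (2024).
7. G. Da Prato, A. Debussche, *Two-dimensional Navier–Stokes equations driven by a space-time white noise*, J. Funct. Anal. 196 (2002).
8. L. Forcella, O. Pocovnicu, *Invariant Gibbs dynamics for two-dimensional fractional wave equations in negative Sobolev spaces*, arXiv:2306.07857.
9. G. W. Ford, M. Kac, P. Mazur, *Statistical mechanics of assemblies of coupled oscillators*, J. Math. Phys. 6 (1965).
10. R. Haag, D. Kastler, E. B. Trych-Pohlmeyer, *Stability and equilibrium states*, Comm. Math. Phys. 38 (1974).
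11. M. Hairer, J. C. Mattingly, *Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing*, Ann. of Math. 164 (2006).
12. E. Hlawka, *Über Integrale auf konvexen Körpern I*, Monatsh. Math. 54 (1950).
13. V. Jakšić, C.-A. Pillet, *Ergodic properties of classical dissipative systems I*, Acta Math. 181 (1998).
14. J. L. Lebowitz, H. A. Rose, E. R. Speer, *Statistical mechanics of the nonlinear Schrödinger equation*, J. Stat. Phys. 50 (1988).
15. R. Liu, N. Tzvetkov, Y. Wang, *Existence, uniqueness, and universality of global dynamics for the fractional hyperbolic $\Phi^4_3$-model*, arXiv:2311.00543.
16. T. J. Lyons, W. A. Zheng, *A crossing estimate for the canonical process on a Dirichlet space and a tightness result*, Astérisque 157–158 (1988).
17. H. P. McKean, *Statistical mechanics of nonlinear wave equations. 3. Metric transitivity for hyperbolic sine-Gordon*, J. Stat. Phys. 79 (1995).
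18. T. Oh, M. Okamoto, L. Tolomeo, *Focusing $\Phi^4_3$-model with a Hartree-type nonlinearity*, Mem. Amer. Math. Soc., no. 1529 (2024).
19. C. Sun, N. Tzvetkov, W. Xu, *Weak universality results for a class of nonlinear wave equations*, arXiv:2206.05945.
20. L. Tolomeo, *Unique ergodicity for a class of stochastic hyperbolic equations with additive space-time white noise*, arXiv:1811.06294.
21. L. Zhang, B. Liu, *Mixing of the white noise KdV flow on the line*, arXiv:2612.17147.
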